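\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}\newcommand{\N}{\mathbb{N}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}\newcommand{\A}{\mathbb{A}}\renewcommand{\SS}{\mathbb{S}}
\newcommand{\sm}{\setminus}\newcommand{\bd}{\partial}\newcommand{\til}{\widetilde}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\newtheorem{corollarymain}[theoremain]{Corollary}
\numberwithin{equation}{section}

\title[A horseshoe theorem for circloids]{A horseshoe theorem for circloids and applications to prime ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

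\begin{abstract}
For a homeomorphism of the annulus isotopic to the identity, we prove that an invariant circloid with more than one rotation number has positive topological entropy on its boundary. This answers a folklore question recorded by Koropecki, with no assumption of attraction, twist or smoothness. The circloid contains a $C^0$-robust rotational horseshoe, and its boundary contains orbits following any prescribed motion with speeds in a compact part of the interior of the rotation interval. Both facts come from a dichotomy: either all wide subcontinua are stretched in the future, or all are stretched in the past, and their two ends move at the extreme speeds. As applications, two invariant disks whose common boundary has zero entropy have matching prime ends rotation numbers, and a pseudo-circle with two rotation numbers has infinite entropy, so it cannot be invariant by a diffeomorphism.
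\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rotation intervals and entropy on circloids}

A degree one map of the circle with two different rotation numbers has positive topological entropy \cite{ALM}. A circle homeomorphism has only one rotation number, but Birkhoff \cite{Bir} found annulus diffeomorphisms with an invariant continuum which separates the annulus irreducibly, as a circle does, and yet has several. Our main result is that every such continuum has positive entropy.

Let $\A=\T^1\times\R$. A \emph{circloid} is a continuum $K\subset\A$ whose complement has exactly two components, both unbounded, and which is minimal with this property. Let $f\colon\A\to\A$ be a homeomorphism isotopic to the identity with $f(K)=K$, and let $F\colon\R^2\to\R^2$ be a lift. We write $\til E$ for the preimage in $\R^2$ of a set $E\subset \A$. The \emph{rotation interval} $[a,b]$ of $K$ is the smallest closed interval containing all the limits
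$$\lim_{n\to\infty}\pr_1(F^n(z)-z)/n,\qquad z\in\til K,$$
which exist. Koropecki \cite{Kor} records the following question, which he attributes to several people (see also \cite[Question 3]{BO}): if $a<b$, must the entropy of $f|_K$ be positive?

Following \cite{PPS}, a \emph{rotational horseshoe} for $f^N$, with integer displacements $p_0<p_1$, is a compact $f^N$-invariant set $\Omega$ with a continuous surjection $\xi\colon\Omega\to\{0,1\}^\Z$ which semiconjugates $f^N$ to the shift, and such that
$$\pr_1(F^{nN}(\til z)-\til z)-\sum_{k=0}^{n-1}p_{\xi(z)_k}$$
is bounded uniformly in $n\geq 0$, $z\in\Omega$ and the lift $\til z$ of $z$.

\begin{theoremain}\label{th:horseshoe}
If the rotation interval $[a,b]$ of an invariant circloid $K$ is not a point, then $f|_{\bd K}$ has positive topological entropy.

More precisely, given $a<a_0<b_0<b$, some power $f^N$ has a rotational horseshoe $\Omega\subset K$ with displacements $p_0\leq Na_0$ and $p_1\geq Nb_0$, such that:
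\begin{itemize}
\item every itinerary is realized by a point of $\Omega\cap\bd K$;
\item every itinerary of period $n$ is realized by a fixed point of $f^{nN}$ in $\Omega$;
\item for every homeomorphism $g$ close enough to $f$ in the compact-open topology, $g^N$ has a rotational horseshoe with the same displacements.
\end{itemize}
\end{theoremain}

Passeggi, Potrie and Sambarino \cite{PPS} obtained robust rotational horseshoes when $K$ is a global attractor, and when it is the Birkhoff attractor of a dissipative twist map. Le Calvez and Tal \cite{LT} gave another proof of positive entropy in the attracting case, using forcing theory. The general case is stated as a conjecture by Passeggi and Tal \cite{PT}. An early preprint version of their paper announced a proof of that conjecture. To our knowledge, it concerned horseshoes of the ambient map and did not place them in $K$.

The minimality of $K$ cannot be weakened to having empty interior, by an example of Walker \cite{Wal}. There is also no lower bound for the entropy in terms of $b-a$ \cite[Theorem B]{PPS}.

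Our second result says that the horizontal motion of an orbit in $\bd K$ can be prescribed up to a bounded error.

\begin{theoremain}\label{th:shadow}
Suppose $a<b$, and let $J\subset(a,b)$ be a compact interval. There is $C>0$ such that, for every real sequence $(t_n)_{n\in\Z}$ with $t_{n+1}-t_n\in J$, some $z\in\bd\til K$ satisfies
$$|\pr_1F^n(z)-t_n|\leq C\quad\text{for all }n\in\Z.$$
In particular, for each $\rho\in(a,b)$ there is a compact invariant subset of $\bd K$ with positive entropy on which $\pr_1(F^n(z)-z)-n\rho$ is uniformly bounded.
\end{theoremain}

It was known that rational elements of $[a,b]$ are realized by periodic orbits. This is due to Barge and Gillette \cite{BG} when $K$ has empty interior and to Koropecki \cite{Kor} in general. Koropecki and Passeggi \cite{KP} showed that these orbits can be found in $\bd K$, and their theorem is our starting point. It is also shown in \cite{Kor} that every element of $[a,b]$ is realized by an ergodic measure on $K$, and all but a discrete set of them by compact invariant sets. We make no claim about bounded deviations at the endpoints $a$ and $b$.

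\subsection{Expanding and contracting circloids}

For a compact set $X\subset\R^2$, let $l(X)=\min\pr_1(X)$ and $r(X)=\max\pr_1(X)$, and call $w(X)=r(X)-l(X)$ its \emph{width}. A \emph{strand} is a continuum contained in $\til K$.

Fix $H$ such that $K\subset\T^1\times(-H,H)$. An \emph{exit path} of a point $u\notin\til K$ is a path in $\R^2\sm\til K$ from $u$ to $\{|\pr_2|\geq H\}$. The \emph{depth} $d(u)$ is the infimum of the widths of its exit paths, and we set $d=\infty$ on $\til K$. This function descends to $\A$. The set $K_R=\{z\in\A: d(z)\geq R\}$ is $K$ with its deep fjords filled in.

When $a<b$, we say that $K$ is \emph{expanding} for $f$ if there is $W>0$ such that, as $n\to\infty$:
\begin{itemize}
\item[(E1)] uniformly over all strands $X$ with $w(X)\geq W$,
$$\frac{l(F^n(X))-l(X)}{n}\to a\quad\text{and}\quad\frac{r(F^n(X))-r(X)}{n}\to b;$$
\item[(E2)] $d\circ f^n\to\infty$ uniformly on $K_W$.
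\end{itemize}
Property (E2) implies that $f^n(K_W)$ converges to $K$. We say that $K$ is \emph{contracting} for $f$ if it is expanding for $f^{-1}$.

\begin{theoremain}\label{th:dichotomy}
An invariant circloid whose rotation interval is not a point is either expanding or contracting, and not both.
\end{theoremain}

In \cite{KP}, one failure of Poincar\'e theory (a vanishing prime ends rotation number with no fixed point in the boundary) is traced to attractors and repellors. Theorem \ref{th:dichotomy} shows that the other failure, non-uniqueness of the rotation number, also comes with a form of attraction or repulsion.

The proof runs as follows. A wide strand passes close to every point of $\bd K$, and among the lifts of a given point there is essentially one which is nearest to it. Comparing the nearest lifts of a slow and a fast periodic point defines the \emph{slope} of the strand. The slope increases under iteration while the strand remains wide, and a large slope forces a large width. This step is modeled on the dragging lemma of Koropecki, Passeggi and Sambarino \cite{KPS}, which concerns essential loops. The main new observation is that the slope is determined, up to a bounded error, by the distances from the strand to the two points. This allows us to pass from one growing strand to all wide strands, and also to paths in the complement of $K$.

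\subsection{Invariant disks and prime ends}

Let now $f$ be an orientation-preserving homeomorphism of $\SS^2$, and write $\rho(f,U)\in\T^1$ for the prime ends rotation number of an invariant open topological disk $U$. The two sides $U,V$ of an invariant simple loop satisfy $\rho(f,U)=-\rho(f,V)$, while in Birkhoff's examples this may fail.

\begin{corollarymain}\label{coro:disks}
Let $U$ and $V$ be disjoint invariant open topological disks with the same boundary $\Lambda$, and suppose that $f|_\Lambda$ has zero entropy. Then $\rho(f,U)=-\rho(f,V)$. If $\SS^2\sm\Lambda$ has a third invariant component, both numbers vanish.
\end{corollarymain}

Thus a Wada continuum with three invariant lakes has positive entropy as soon as one of them has nonzero prime ends rotation number.

\subsection{Pseudo-circles and dimension}

We return to the annulus. A continuum is \emph{hereditarily indecomposable} if none of its subcontinua is the union of two proper subcontinua. The pseudo-circle is a circloid of this kind, and Boro\'nski and Oprocha \cite{BO} constructed a homeomorphism for which it has more than one rotation number. No such example can be differentiable:

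\begin{theoremain}\label{th:pseudo}
Let $K$ be an invariant circloid whose rotation interval is not a point.
\begin{itemize}
\item[(1)] If $\bd K$ is hereditarily indecomposable, then $f|_{\bd K}$ has infinite entropy, and so it is not Lipschitz.
\item[(2)] If $f|_{\bd K}$ is bi-Lipschitz, then $\bd K$ has Hausdorff dimension greater than $1$.
\end{itemize}
In particular, a $C^1$ diffeomorphism has a unique rotation number on any invariant essential pseudo-circle.
\end{theoremain}

\section{Notation and preliminaries}

We denote by $\pi\colon\R^2\to\A$ the covering map, by $T$ the translation by $(1,0)$, and by $B(z,\eps)$ the open Euclidean ball. The annulus has the quotient metric. Except in Theorem \ref{th:mats} and \S\ref{sec:disks}, $K$ is an $f$-invariant circloid with rotation interval $[a,b]$, where $a<b$, and $\Lambda=\bd K$.

\subsection{Continua}

A continuum \emph{crosses} a vertical strip $[s,t]\times\R$ if it is contained in the strip and meets both of its boundary lines. We use the following classical facts (see \cite{Nad, New}).

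\begin{itemize}
\item[(P1)] A continuum $X$ meeting two disjoint closed sets has a subcontinuum which meets both and avoids their interiors. In particular, if $[s,t]\subset\pr_1(X)$, some subcontinuum of $X$ crosses $[s,t]\times\R$. Also, each point of $X$ lies in subcontinua of $X$ of every width between $0$ and $w(X)$.
\item[(P2)] In a rectangle, a continuum joining two opposite sides meets every continuum joining the other two. A compact set meeting every path between two opposite sides contains a continuum joining the other two.
\end{itemize}

We call a continuum $X\subset\R^2$ \emph{free} if $X\cap TX=\emptyset$. Brouwer's lemma, applied to $T$ as in \cite[\S4.1]{KP}, gives:
\begin{itemize}
\item[(P3)] If $X$ is free, then $X\cap T^kX=\emptyset$ for all $k\neq0$.
\end{itemize}

\subsection{Circloids and rotation numbers}

Let $U_+$ and $U_-$ be the upper and lower components of $\A\sm K$. The minimality in the definition of circloid is equivalent to $\bd U_+=\bd U_-=\bd K$ (see \cite{Kor}). The sets $\til U_\pm$ are connected. Since $\til\Lambda$ separates them, (P2) shows that every vertical strip is crossed by a continuum in $\til\Lambda$.

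By the usual argument with invariant measures \cite{Kor}, for each $\eta>0$ and all large $n$,
\begin{equation}\label{eq:uniform}
a-\eta\leq\pr_1(F^n(z)-z)/n\leq b+\eta\quad\text{for all }z\in\til K.
\end{equation}

\begin{theorem}[{\cite[Theorem G]{KP}}]\label{th:KP}
If $a<b$, then for each rational $p/q\in[a,b]$ there is $z\in\til\Lambda$ with $F^q(z)=T^pz$.
\end{theorem}

The next result is needed only for Corollary \ref{coro:disks}.

\begin{theorem}[\cite{Mat, HC}]\label{th:mats}
For any invariant circloid, the prime ends rotation numbers of $U_+$ and $U_-$, computed for the lift $F$ and in the direction of $T$, belong to the rotation interval.
\end{theorem}

\subsection{Depth}

\begin{lemma}\label{lem:depth}
The following properties hold.
\begin{itemize}
\item[(1)] Any neighborhood of $K$ contains $K_R$ for $R$ large enough.
\item[(2)] The function $|d\circ f-d|$ is bounded on $\A\sm K$.
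\item[(3)] Each $u\notin\til K$ is the initial point of a path $\Gamma\colon[0,\infty)\to\R^2\sm\til K$ along which $|\pr_2|\to\infty$, and whose initial segments are free and have width at most $d(u)+2$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\A\sm K$ the function $d$ is finite, locally $1$-Lipschitz, and zero outside $\T^1\times(-H,H)$. This gives (1).

For (2), note that $d$ is bounded on $f(\{|\pr_2|\geq H\})$ by (1). For any other point, exit paths may be truncated so as to lie in $\R\times[-H,H]$, where $F$ changes widths by a bounded amount. The image of such a path ends at a point of bounded depth. So $d\circ f-d$ is bounded above, and the same argument applies to $f^{-1}$.

For (3), suppose $u\in\til U_+$, the other case being symmetric. Let $\Sigma\subset\A$ be the vertical half-line going up from a highest point of $K$. The connected set $\Sigma\cup K\cup U_-$ joins the two ends of $\A$, so its complement contains no homotopically nontrivial loop. Hence each component of $\til U_+\sm\til\Sigma$ is disjoint from its image by $T$. Take an exit path of $u$ of width less than $d(u)+1$, and extend it by a horizontal segment of length $1$. Follow this path until it first meets $\til\Sigma$, and from there go up along $\til\Sigma$. The resulting path has the required properties.
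\end{proof}

\section{Preliminary lemmas}

\subsection{Wide strands are dense}

A set $X\subset\R^2$ is \emph{$\eps$-dense} if $\dist(z,\pi(X))<\eps$ for every $z\in\Lambda$. The first two items below go back to \cite[Lemma 2.1]{BG}; see also \cite{Kor}.

\begin{lemma}\label{lem:dense}
For each $\eps>0$ there is $M=M(\eps)$ such that:
\begin{itemize}
\item[(1)] if $z\in\til\Lambda$, every strand $X$ with $[\pr_1z-M,\pr_1z+M]\subset\pr_1(X)$ meets $B(z,\eps)$;
\item[(2)] every strand of width at least $M$ is $\eps$-dense;
\item[(3)] if $u\notin\til K$ and $d(u)\geq M$, every exit path of $u$ is $\eps$-dense.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. Every ball centered at $z\in\til\Lambda$ meets both $\til U_+$ and $\til U_-$. So there is a path $\gamma_z$ in $\R\times[-H,H]$, from the top to the bottom, consisting of a path in $\til U_+$, a path in $B(z,\eps)$ and a path in $\til U_-$. Covering $\Lambda$ by finitely many balls of radius $\eps/2$, we may choose these paths with $\pr_1(\gamma_z)\subset(\pr_1z-m,\pr_1z+m)$, where $m$ is independent of $z$. Let $M=4m+2$.

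By (P2), a continuum in $\R\times[-H,H]$ whose projection contains $[\pr_1z-m,\pr_1z+m]$ meets $\gamma_z$. In particular, one of width at least $2m+1$ meets a translate of $\gamma_z$. A strand can meet $\gamma_z$ only in $B(z,\eps)$, which proves (1) and (2).

Suppose that an exit path $\beta\subset\R\times[-H,H]$ of $u$ avoids all translates of $B(z,\eps)$. Follow $\beta$ until it ends or first meets a translate of $\gamma_z$. This part has width at most $2m+1$. In the second case we have reached the first or the third piece of that translate, and we continue along this piece to $\{|\pr_2|=H\}$. Thus $d(u)\leq4m+1<M$, proving (3).
\end{proof}

The next lemma is a form of the known fact that a circloid with two rotation numbers is not compactly generated \cite{BG, JP, JK}. We include a proof of the version we need.

\begin{lemma}\label{lem:free}
Every strand is free.
\end{lemma}

\begin{proof}
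Otherwise Zorn's lemma provides a strand $Z$ which is minimal among those that are not free. We may assume $\pr_1(Z)\subset[0,s]$ for some $s$.

By Lemma \ref{lem:dense}(1), a closed set contains $\til\Lambda$ whenever it contains strands whose projections cover any given compact interval. This applies to $\bigcup_kT^kZ$, so $\Lambda\subset\pi(Z)$.

We claim that no strand $X$ with $w(X)>2s+2$ is free. Join a leftmost and a rightmost point of $X$ to $\til\Lambda$ by vertical segments in $\til K$, possibly degenerate. They end in sets $T^iZ$ and $T^jZ$, with $i\leq l(X)$ and $j\geq r(X)-s$. The union of $X$, the two segments, and all $T^kZ$ with $k\leq i$ or $k\geq j$, again contains $\til\Lambda$. Hence $X$ contains every point of $\til\Lambda$ with first coordinate in $(l(X)+s,r(X)-s)$. Two such points differ by $T$, which proves the claim.

Each $F^n(Z)$ is also minimal among non-free strands. The claim and (P1) then give $w(F^n(Z))\leq2s+2$ for all $n$. This is impossible, since by Theorem \ref{th:KP} the set $Z$ contains lifts of periodic points with different rotation numbers.
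\end{proof}

\subsection{Dragging lemma}

Let $X$ be a free continuum. A point $\til z\in\R^2$ \emph{sees} $X$ if there is an arc in $B(\til z,1/4)$, possibly degenerate, which joins $\til z$ to a point of $X$ and meets $\bigcup_kT^kX$ only at that point.

\begin{lemma}\label{lem:see}
If $\til z$ and $T^k\til z$ both see $X$, then $|k|\leq1$.
\end{lemma}

\begin{proof}
Let $e$ and $e'$ be the corresponding arcs. The continuum $E=e\cup T^{-k}e'$ lies in $B(\til z,1/4)$, and it meets $T^jX$ exactly when $j\in\{0,-k\}$. If $|k|\geq2$, then $X\cup E$ is a free continuum which meets its image by $T^{-k}$, contradicting (P3).
\end{proof}

For $z\in\A$, let $z_X$ be the lift of $z$ nearest to $X$ (the leftmost one, if there are several), and put $\phi_X(z)=\pr_1(z_X)$. If $\dist(z,\pi(X))<1/4$, then every nearest lift sees $X$ along a segment, and
\begin{equation}\label{eq:phi}
l(X)-1/4\leq\phi_X(z)\leq r(X)+1/4.
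\end{equation}

\begin{lemma}[Dragging lemma]\label{lem:drag}
Let $G$ be a power of $F$, and let $z\in\A$ have a lift with $G(\til z)=T^p\til z$. There is $\eps>0$ such that every free continuum $X$ with $\dist(z,\pi(X))<\eps$ satisfies
$$\dist(z,\pi(G(X)))<1/4\quad\text{and}\quad|\phi_{G(X)}(z)-\phi_X(z)-p|\leq1.$$
\end{lemma}

\begin{proof}
Choose $\eps<1/4$ with $G(B(\til z,\eps))\subset B(T^p\til z,1/4)$. The image of a shortest segment from $z_X$ to $X$ shows that $T^pz_X$ sees the free continuum $G(X)$. This gives the first inequality. Then $z_{G(X)}$ also sees $G(X)$, and Lemma \ref{lem:see} gives the second.
\end{proof}

\subsection{Slopes}\label{sec:slopes}

Using Theorem \ref{th:KP}, fix periodic points $x,y\in\Lambda$ with rotation numbers $\rho_x<\rho_y$. The \emph{slope} of a free continuum $X$ is
$$\sigma(X)=\phi_X(y)-\phi_X(x).$$
Note that $\sigma(TX)=\sigma(X)$. We call $X$ \emph{admissible} if it is a strand, or a free continuum disjoint from $\til K$. Let $\eps_1=\min\{1/4,\dist(x,y)/2\}$.

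\begin{lemma}[Comparison lemma]\label{lem:compare}
Let $X$ be admissible and let $X'$ be a strand. Suppose that
$$\dist(x,\pi(X))=\dist(x,\pi(X'))<\eps_1,\qquad\dist(y,\pi(X))=\dist(y,\pi(X'))<\eps_1.$$
Then $|\sigma(X)-\sigma(X')|\leq2$.
\end{lemma}

\begin{proof}
Translating $X'$, we may assume $x_{X'}=x_X$. Then $y_{X'}=T^ky_X$, where $k=\sigma(X')-\sigma(X)$.

Suppose first that $X$ meets some $T^jX'$. Then $X\cup T^jX'$ is a strand, so it is free. Both $x_X$ and $T^jx_X$ are lifts of $x$ nearest to it, and both $y_X$ and $T^{j+k}y_X$ are lifts of $y$ nearest to it. By Lemma \ref{lem:see}, $|j|\leq1$ and $|j+k|\leq1$, so $|k|\leq2$.

Otherwise, the translates of $X$ and $X'$ are pairwise disjoint. Let $E_x$ be the union of shortest segments from $x_X$ to $X$ and to $X'$. Let $E_y$ be the union of shortest segments from $y_X$ to $X$ and to $T^{-k}X'$. By the equality of the distances, these segments meet translates of $X$ or $X'$ only at their final points. So among these translates, $E_x$ meets only $X$ and $X'$, and $E_y$ meets only $X$ and $T^{-k}X'$. By the choice of $\eps_1$, the translates of $E_x$ and $E_y$ are pairwise disjoint. If $|k|\geq2$, it follows that $X\cup X'\cup E_x\cup E_y$ is a free continuum which meets its image by $T^{-k}$, contradicting (P3).
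\end{proof}

\section{Expanding and contracting circloids: proof of Theorem \ref{th:dichotomy}}

Let $q$ be a common period of $x$ and $y$ with $q(\rho_y-\rho_x)\geq3$, and let $G=F^q$. Choose $\eps_0<\eps_1$ so that Lemma \ref{lem:drag} holds with $\eps_0$ for both $G$ and $G^{-1}$, at both $x$ and $y$. We say that a free continuum $X$ is \emph{anchored} if $x$ and $y$ are at distance less than $\eps_0$ from $\pi(X)$. For such $X$, Lemma \ref{lem:drag} and \eqref{eq:phi} give
\begin{gather}
\sigma(G(X))\geq\sigma(X)+1,\qquad\sigma(G^{-1}(X))\leq\sigma(X)-1,\label{eq:grow}\\
|\sigma(G^j(X))|\leq w(G^j(X))+1\quad\text{for }j\in\{-1,0,1\}.\label{eq:width}
\end{gather}
Consequently, for $n\geq1$,
\begin{equation}\label{eq:iterate}
\text{if $X,\dots,G^{n-1}(X)$ are anchored, then }w(G^n(X))\geq\sigma(X)+n-1.
\end{equation}

Let $M=M(\eps_0)$ be given by Lemma \ref{lem:dense}, so that strands of width at least $M$ are anchored. Let $L$ bound the change in widths of strands, and in depths of points outside $\til K$, under $G$ and $G^{-1}$. We will use the following remark three times.

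\begin{lemma}\label{lem:sequence}
Let $c\geq0$. Suppose that a sequence $(w_n)_{n\geq0}$ satisfies $w_{n+1}\geq w_n-L$, and that $w_n\geq n-c$ whenever $n\geq1$ and $w_0,\dots,w_{n-1}\geq M$. If $w_0\geq M+L(M+c)$, then $w_n\geq n-c$ for all $n$.
\end{lemma}

\begin{proof}
We have $w_n\geq M$ for $n\leq M+c$ by the first hypothesis, and then for all $n$ by induction using the second.
\end{proof}

\subsection{One growing strand}

Fix any strand $Z$ with $w(Z)\geq M+L(M+1)$. Replacing $f$ by $f^{-1}$ exchanges the roles of $x$ and $y$. This changes the sign of $\sigma$ and leaves $\eps_0$, $M$ and $L$ unchanged. We may therefore assume $\sigma(Z)\geq0$, and we will show that $K$ is then expanding.

By \eqref{eq:iterate}, Lemma \ref{lem:sequence} applies to $w(G^n(Z))$ with $c=1$. Thus $w(G^n(Z))\to\infty$.

\subsection{A lower bound for all slopes}

\begin{proposition}\label{pro:slope}
If $X$ is admissible and anchored, and $x,y\notin\pi(X)$, then $\sigma(X)\geq-w(Z)-3$.
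\end{proposition}

\begin{proof}
Let $D_x$ and $D_y$ be the closed disks centered at $x$ and $y$ with radii $\dist(x,\pi(X))$ and $\dist(y,\pi(X))$. They are disjoint and have positive radii. By Lemma \ref{lem:dense}, some $G^n(Z)$ with $n\geq0$ meets both $\til D_x$ and $\til D_y$. By (P1), it contains a strand $X'$ which meets both sets and avoids their interiors. Then $X'$ is anchored, and Lemma \ref{lem:compare} gives $\sigma(X)\geq\sigma(X')-2$.

Let $m\geq0$ be the smallest integer such that $m=n$ or $w(G^{-m}(X'))<M$. In both cases $w(G^{-m}(X'))\leq w(Z)$. The strands $G^{-j}(X')$ with $0\leq j<m$ are anchored, so \eqref{eq:grow} and \eqref{eq:width} give
$$\sigma(X')\geq\sigma(G^{-m}(X'))+m\geq-w(Z)-1.\qedhere$$
\end{proof}

\subsection{Growth of widths and depths}

Put $c=w(Z)+4$, $W_0=M+L(M+c+2)$ and $W=3W_0+2$.

Let $X$ be a strand of width at least $W$. It contains three disjoint strands of width $W_0$. Being free, $X$ contains at most one lift of $x$ and one of $y$, so one of the three, say $X_0$, contains no such lift. By \eqref{eq:iterate} and Proposition \ref{pro:slope}, Lemma \ref{lem:sequence} applies to $w(G^n(X_0))$. Hence
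\begin{equation}\label{eq:all}
w(G^n(X))\geq n-c\quad\text{for all $n\geq0$ and all strands with }w(X)\geq W.
\end{equation}

Next let $u\notin\til K$ have depth at least $W$, and put $w_n=d(G^n(u))$. Suppose that $w_0,\dots,w_{n-1}\geq M$. Let $\Gamma$ be the path from $G^n(u)$ given by Lemma \ref{lem:depth}(3). For $0\leq j<n$, the path $G^{j-n}(\Gamma)$ begins with an exit path of $G^j(u)$, which is $\eps_0$-dense by Lemma \ref{lem:dense}(3). So if $\Gamma_0$ is a long enough initial segment of $\Gamma$ and $X=G^{-n}(\Gamma_0)$, then $X,\dots,G^{n-1}(X)$ are anchored. Moreover, $X$ is free and disjoint from $\til K$. By \eqref{eq:iterate} and Proposition \ref{pro:slope},
$$w_n+2\geq w(\Gamma_0)\geq n-c.$$
Lemma \ref{lem:sequence} now gives $d(G^n(u))\geq n-c-2$ for all $n$. Together with Lemma \ref{lem:depth}(2), this proves (E2).

\subsection{The speeds of the two ends}

Let $\eta>0$. By Theorem \ref{th:KP} there is a periodic point $z\in\Lambda$ with rotation number $\rho>b-\eta$. Let $m>1/\eta$ be a period of $z$, and let $\eps<1/4$ be given by Lemma \ref{lem:drag} for $z$ and $F^m$. By \eqref{eq:all} and Lemma \ref{lem:dense}, there is $n_0$ such that $F^n(X)$ is $\eps$-dense for all $n\geq n_0$ and all strands $X$ of width $W$. Applying Lemma \ref{lem:drag} $k$ times and using \eqref{eq:phi}, we obtain
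$$r(F^{n_0+km}(X))\geq l(F^{n_0}(X))+km\rho-k-1/2.$$
Hence there is $C$, independent of $X$, such that
$$r(F^n(X))-r(X)\geq n(b-2\eta)-C\quad\text{for all }n\geq0.$$
The same holds for any wider strand, since it contains a strand of width $W$ with the same value of $r$. The matching upper bound is \eqref{eq:uniform}. The left end is treated in the same way, with a rotation number close to $a$. This proves (E1).

Finally, $K$ cannot be both expanding and contracting. Otherwise, for large $n$, both $F^n$ and $F^{-n}$ would strictly increase the width of every sufficiently wide strand. \qed

\section{Horseshoes: proofs of Theorems \ref{th:horseshoe} and \ref{th:shadow}}

Each of these statements holds for $f$ if it holds for $f^{-1}$. So we assume that $K$ is expanding, with constant $W$. The way symbolic dynamics is extracted from the stretching of continua follows Kennedy and Yorke \cite{KY}.

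\subsection{Proof of Theorem \ref{th:shadow}}\label{sec:shadow}

Write $J=[a',b']$. By (E1) there is $N$ such that every strand $X$ of width at least $W$ satisfies
$$\pr_1(F^N(X))\supset[l(X)+Na',\,r(X)+Nb'].$$
Given $(t_n)$, let $S_k=[t_{kN},t_{kN}+W]\times\R$. If a strand crosses $S_k$, its image by $F^N$ contains a strand crossing $S_{k+1}$. Starting with a continuum in $\til\Lambda$ which crosses $S_{-n}$, we find $z\in\til\Lambda$ with $F^{kN}(z)\in S_k$ for $|k|\leq n$. By compactness, some $z\in\til\Lambda$ has this property for all $k\in\Z$. The displacement of $F$ is bounded on $\til\Lambda$, so the first claim follows.

Given $\rho\in(a,b)$, apply this to an interval $J=[\rho-\eta,\rho+\eta]$, and choose $m$ with $m\eta\geq4C+1$. For $\omega\in\{0,1\}^\Z$, let $t_{km}=km\rho+\omega_km\eta$, interpolate linearly, and let $z_\omega$ be a corresponding point. It projects into the compact invariant set $\Lambda_\rho\subset\Lambda$ of points whose lifts $z$ satisfy
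$$|\pr_1(F^i(z)-F^j(z))-(i-j)\rho|\leq2C+m\eta\quad\text{for all }i,j\in\Z.$$
If $\delta<1/2$ is small enough, two orbits in $\Lambda$ which stay $\delta$-close during some time have lifts which do the same. Their total displacements then differ by less than $1$. But if $\omega_0=\omega_0'$ and $\omega_k\neq\omega_k'$, the displacements of $z_\omega$ and $z_{\omega'}$ under $F^{km}$ differ by at least $m\eta-4C\geq1$. So $\Lambda_\rho$ contains $2^n$ orbits which are $\delta$-separated up to time $nm$, and its entropy is positive. \qed

\subsection{Stretching in the fjords}

We turn to Theorem \ref{th:horseshoe}. Fix numbers
$$a<a_2<a_1<a_0<b_0<b_1<b_2<b.$$
By (E1) there is $N_0$ such that every strand $X$ of width $W$ satisfies
$$l(F^{N_0}(X))<l(X)+N_0a_2\quad\text{and}\quad r(F^{N_0}(X))>r(X)+N_0b_2.$$
By compactness in the Hausdorff topology, there is a neighborhood $V$ of $K$ such that these inequalities hold for all continua of width $W$ in $\til V$. By (P1), they also hold for all wider continua in $\til V$.

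By (E2), Lemma \ref{lem:depth}(1) and continuity, there is $R\geq W$ such that $f^n(K_R)\subset V$ for all $n\geq0$. Iterating, for every positive multiple $N$ of $N_0$ and every continuum $X\subset\til K_R$ with $w(X)\geq W$, we get
\begin{equation}\label{eq:stretch}
\pr_1(F^N(X))\supset[l(X)+Na_2,\,r(X)+Nb_2].
\end{equation}

\subsection{A rectangle}

Let $D=2R+W$, and consider the strips
$$S=[0,D]\times\R,\qquad S'=[R,R+W]\times\R.$$
Let $O_+$ and $O_-$ be the components of $S\sm\til K$ which are unbounded above and below, respectively. Their points have depth at most $D$. On the other hand $S'\sm(O_+\cup O_-)\subset\til K_R$, because an exit path starting in that set must leave $S$.

The boundary of $O_\pm$ in $S$ is a compact subset of $\til\Lambda$ separating the top of $S$ from the bottom. By (P2), it contains a continuum $Y_\pm$ crossing $S$. Let $V_\pm$ be the component of $S\sm(Y_+\cup Y_-)$ containing $O_\pm$, and put
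$$Q=S\sm(V_+\cup V_-).$$
Then $V_+\neq V_-$, the set $Q$ is compact, and $Q\cap S'\subset\til K_R$.

\begin{claim}\label{claim:inside}
A continuum $X$ which crosses $S$ and avoids $O_\pm$ and $Y_\pm$ lies in the interior of $Q$ relative to $S$.
\end{claim}

\begin{proof}
It suffices to show that $X$ avoids $V_\pm$. Suppose that $X$ meets $V_+$, so $X\subset V_+$. Then $X$ is connected to the top of $S$ in $S\sm Y_+$. Since $O_+\cup Y_+$ is connected, $Y_+$ is also connected to the top of $S$ in $S\sm X$. Whichever of $X$ and $Y_+$ contains a lowest point of $X\cup Y_+$ is connected to the bottom of $S$ in the complement of the other. Thus one of the two continua fails to separate the top of $S$ from the bottom, contradicting (P2). The case of $V_-$ is symmetric.
\end{proof}

If $N$ is a large enough multiple of $N_0$, there are integers $p_0\in[Na_1,Na_0]$ and $p_1\in[Nb_0,Nb_1]$ with $p_1-p_0>D$ such that, for $i\in\{0,1\}$:
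\begin{itemize}
\item[(i)] if a continuum $X\subset Q$ crosses $S'$, the interior of $\pr_1(F^N(X))$ contains $[p_i,p_i+D]$;
\item[(ii)] $F^N(Q\cap S')$ avoids $T^{p_i}O_\pm$;
\item[(iii)] $F^N(S')$ avoids $T^{p_i}Y_\pm$.
\end{itemize}
Indeed, (i) follows from \eqref{eq:stretch}. Item (ii) holds because, by (E2), all points of $F^N(\til K_R)$ have depth greater than $D$. For (iii), the strands $F^{-N}(Y_\pm)$ have width less than $W$, since otherwise \eqref{eq:stretch} would give $w(Y_\pm)>D$. So (iii) only requires $p_i$ to avoid two intervals of length $2W$. We fix such $N$, $p_0$ and $p_1$.

By a \emph{rectangle} we mean the closed region of $S$ between two disjoint simple arcs which cross $S$ and meet $\bd S$ only at their endpoints. Each neighborhood of $Q$ contains a rectangle containing $Q$. To obtain one, take a sufficiently small closed polygonal neighborhood of $Y_+\cup Y_-$ in $S$, and add the bounded components of its complement in $S$.

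For $g$ close to $f$, let $G$ be the lift of $g^N$ close to $F^N$, and put $G_i=T^{-p_i}G$.

\begin{claim}\label{claim:markov}
There are a rectangle $P\supset Q$ and a neighborhood of $f$ such that, for $g$ in this neighborhood and $i\in\{0,1\}$, every continuum in $P$ crossing $S$ has a subcontinuum in $S'$ whose image by $G_i$ lies in $Q$ and crosses $S$.
\end{claim}

\begin{proof}
Otherwise the conclusion fails, for a fixed $i$, for maps $g_k\to f$ and continua $X_k$ which cross $S$ and lie in the $1/k$-neighborhood of $Q$. Write $G_{i,k}$ for the corresponding maps. Choose $X_k'\subset X_k$ crossing $S'$. Along a subsequence, $X_k'$ converges to a continuum $X'\subset Q$ crossing $S'$.

By (i), for large $k$ the set $G_{i,k}(X_k')$ contains a continuum $Z_k$ crossing $S$. Along a further subsequence, $Z_k$ converges to a continuum in $T^{-p_i}F^N(X')$ which crosses $S$. By (ii), (iii) and Claim \ref{claim:inside}, this limit lies in the interior of $Q$ relative to $S$. So $Z_k\subset Q$ for large $k$, and $G_{i,k}^{-1}(Z_k)$ contradicts the choice of $X_k$.
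\end{proof}

\subsection{Proof of Theorem \ref{th:horseshoe}}

Let $P$ and $g$ be as in Claim \ref{claim:markov}. For $\omega\in\{0,1\}^\Z$, an \emph{$\omega$-chain} is a sequence $(z_k)_{k\in\Z}$ in $Q\cap S'$ with $z_{k+1}=G_{\omega_k}(z_k)$. Applying Claim \ref{claim:markov} repeatedly, starting from $Y_+$, we get arbitrarily long finite pieces of such sequences. By compactness, there is an $\omega$-chain for every $\omega$.

Let $\Omega$ be the set of points $\pi(z_0)$, over all chains. It is compact and $g^N$-invariant, and
$$\Big|\pr_1(G^n(z_0)-z_0)-\sum_{k=0}^{n-1}p_{\omega_k}\Big|\leq W\quad\text{for all }n\geq0.$$
Since $p_1-p_0>2W$, the displacement of $\pi(z_k)$ under $G$ determines $\omega_k$. Hence $\omega$ is a continuous function of $\pi(z_0)$, and $\Omega$ is a rotational horseshoe for $g^N$.

From now on $g=f$. For any chain and any $k\geq 0$, we have $\pi(z_0)\in f^{kN}(K_R)$. By (E2) this point has infinite depth, so $\Omega\subset K$. The chains obtained from $Y_+$ lie in $\til\Lambda$, so every itinerary is realized in $\Omega\cap\Lambda$. In particular, the entropy of $f|_\Lambda$ is at least $(\log2)/N$.

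For periodic points we use an argument of Papini and Zanolin \cite{PZ}. Let $\omega$ have period $n$, and let $\Phi=G_{\omega_{n-1}}\circ\dots\circ G_{\omega_0}$. Let $E$ be the compact set of those $z_0\in P$ whose successive images $z_{k+1}=G_{\omega_k}(z_k)$ satisfy $z_k\in S'$ and $z_{k+1}\in Q$ for $0\leq k<n$. Choose a homeomorphism $(h_1,h_2)\colon P\to[0,1]^2$ such that $h_1$ is $0$ and $1$ on the two vertical sides.

By Claim \ref{claim:markov}, each path in $P$ joining the vertical sides contains a continuum in $E$ whose image by $\Phi$ also joins them. The function $h_1\circ\Phi-h_1$ vanishes somewhere on this continuum. By (P2), its zero set in $E$ contains a continuum joining the top of $P$ to the bottom, and on it $h_2\circ\Phi-h_2$ vanishes somewhere. This gives a fixed point of $\Phi$ in $E$, and hence an $\omega$-chain of period $n$. \qed

\section{Prime ends, pseudo-circles and dimension}

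\subsection{Proof of Corollary \ref{coro:disks}}\label{sec:disks}

Modifying $f$ in compact subsets of $U$ and $V$, we may assume that there are fixed points $u\in U$ and $v\in V$. This changes neither $f|_\Lambda$ nor the prime ends rotation numbers. In the annulus $\SS^2\sm\{u,v\}$, the set $K=\SS^2\sm(U\cup V)$ is an invariant circloid with boundary $\Lambda$. By Theorem \ref{th:horseshoe}, its rotation interval is a single number $\rho$.

The disks $U$ and $V$ induce opposite orientations on the annular direction. So Theorem \ref{th:mats} gives $\rho(f,U)=-\rho(f,V)=\pm\rho$ modulo $\Z$. If there is a third invariant component, we may create a fixed point in it in the same way. That point belongs to $K$, so $\rho$ is an integer. \qed

\subsection{Proof of Theorem \ref{th:pseudo}}

We may again assume that $K$ is expanding. For part (1), suppose that $\Lambda$ is hereditarily indecomposable.

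\begin{claim}\label{claim:many}
For each $k\in\N$ there is $\delta>0$ such that every continuum in $\til\Lambda$ of width $W+1$ contains $k$ continua of width $W$ whose projections to $\A$ are at pairwise distance at least $\delta$.
\end{claim}

\begin{proof}
Suppose that $X_n$ is a counterexample for $\delta=1/n$. Translating and passing to a subsequence, we may assume that $X_n$ converges to a continuum $X\subset\til\Lambda$ of width $W+1$. By Lemma \ref{lem:free}, $\pi$ is injective on $X$, so $X$ is indecomposable. It therefore has infinitely many pairwise disjoint composants \cite{Nad}. Thus there are points $z_1,\dots,z_k\in X$, no two of which lie in a proper subcontinuum of $X$.

Choose $z_i^n\in X_n$ converging to $z_i$, and by (P1) continua $Y_i^n\subset X_n$ of width $W$ containing $z_i^n$. Along a subsequence, $Y_i^n$ converges to a continuum $Y_i\subset X$ of width $W$ containing $z_i$. Each $Y_i$ is proper, so it lies in the composant of $z_i$. The compact sets $\pi(Y_i)$ are then pairwise disjoint, which contradicts the choice of $X_n$ for large $n$.
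\end{proof}

Fix $N$ such that $w(F^N(X))\geq W+1$ for every strand $X$ of width $W$. The image by $F^N$ of each of the $k$ continua in Claim \ref{claim:many} contains a continuum to which the claim applies again. Repeating $n$ times, we obtain $k^n$ points of $\Lambda$ which are $(n,\delta)$-separated for $f^N$. So the entropy of $f|_\Lambda$ is at least $(\log k)/N$. Since $N$ does not depend on $k$, the entropy is infinite. A Lipschitz map of a compact subset of a surface has finite entropy \cite[Theorem 3.2.9]{KH}, so (1) follows.

For part (2), use (E1) to choose $N$ and numbers $p_0,p_1$ with $p_1-p_0\geq2W+1$, such that $\pr_1(F^N(X))$ contains $\pr_1(X)+p_0$ and $\pr_1(X)+p_1$ for every strand $X$ of width $W$. The map $F^{-N}|_{\til\Lambda}$ has bounded displacement and lifts a Lipschitz map, so it has some Lipschitz constant $\lambda\geq2$.

For $\omega=(\omega_1,\omega_2,\dots)\in\{0,1\}^\N$, put $t_k=-(p_{\omega_1}+\dots+p_{\omega_k})$. As in \S\ref{sec:shadow}, for each $n$ there is a continuum in $\til\Lambda$ crossing $[0,W]\times\R$ whose image by $F^{-kN}$ lies in $[t_k,t_k+W]\times\R$ for $1\leq k\leq n$. Fix $s\in[0,W]$. By compactness, there is $z_\omega\in\til\Lambda$ with
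$$\pr_1z_\omega=s\quad\text{and}\quad\pr_1F^{-kN}(z_\omega)\in[t_k,t_k+W]\text{ for all }k\geq1.$$
If $\omega$ and $\omega'$ first differ at index $k$, the images of $z_\omega$ and $z_{\omega'}$ by $F^{-kN}$ are at distance at least $1$. Hence $|z_\omega-z_{\omega'}|\geq\lambda^{-k}$.

Give $\{0,1\}^\N$ the metric $2^{-k}$, for which it has dimension $1$. The map $z_\omega\mapsto\omega$ is then H\"older with exponent $\tau=\log2/\log\lambda$. So $\til\Lambda\cap(\{s\}\times\R)$ has Hausdorff dimension at least $\tau$ for every $s\in[0,W]$. By Marstrand's slicing inequality \cite[Chapter 7]{Fal}, almost every vertical slice of $\til\Lambda$ has dimension at most $\max\{0,\dim_H\Lambda-1\}$. Therefore $\dim_H\Lambda\geq1+\tau$. \qed

\end{document}
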